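\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{asn}{Assumption}
\newtheorem{lem}{Lemma}
\DeclareMathOperator{\tr}{trace}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ipd}[2]{\langle #1,#2\rangle_{\sim}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title{Local Projections vs.\ VARs With Many Regressors:\\ The Exact Bias-Variance Trade-Off}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the joint limit distribution of least-squares Local Projection (LP) and Vector Autoregression (VAR) impulse response estimators when the number of regressors is proportional to the sample size and the horizon is comparable to the lag length. The data are Gaussian, have infinite-order dynamics, and include a growing number of series. In this regime the familiar equivalence of the two methods fails. At horizons up to the lag length both are asymptotically unbiased, but the VAR has strictly smaller variance, given by an explicit renewal equation. An LP with few lags is strictly better than both and attains the efficiency bound, which no VAR does. At longer horizons we obtain the exact bias and variance of the VAR under local mis-specification. The proof couples the sample to a random matrix model in which the sample partial autocorrelations are independent.
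\end{abstract}

\section{Introduction}

Should impulse responses be estimated by Local Projections (Jord\`a, 2005) or by Vector Autoregressions (Sims, 1980)? The prevailing answer rests on an equivalence. An LP and a VAR with $p$ lags agree in large samples at horizons $h\le p$, and they trade off bias against variance at horizons $h>p$ (Plagborg-M{\o}ller and Wolf, 2021). Li, Plagborg-M{\o}ller and Wolf (2024) measured that trade-off by simulation. Montiel Olea, Plagborg-M{\o}ller, Qian and Wolf (2025, 2026) then showed that a VAR is robust to mis-specification only when it has enough lags to be equivalent to LP. Accordingly, they recommend either LP or a VAR with many lags.

This theory treats the number of regressors as negligible relative to the sample size $T$. For the recommended VARs it is not. The baseline design of Li et al.\ has $n=6$ series, $T=200$ quarters, and horizons up to 20. A VAR with $p=20$ then has 120 regressors in each equation. Existing results do not describe such an estimator.

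In this paper we solve the comparison in the regime
\[
np/T\to c\in[0,1),\qquad nh/T\to x\in(0,\infty),
\]
with $n$ growing more slowly than $\sqrt T$. The object of interest is a cumulative impulse response, such as the response of the level of output when output enters in growth rates. Theorem~\ref{thm:main} gives the joint limit distribution of the two estimators under local mis-specification. In suitable units, LP has no bias and variance $x/(1-c)$. The VAR has variance $V_c(x)$, the renewal function of a truncated Pareto distribution, and its bias is an explicit integral of the same function. Three lessons follow.

\begin{enumerate}
\item LPs and VARs with the same lags are not equivalent at horizons $h\le p$. Both are unbiased there, but the VAR is strictly more precise. Their difference is of the same order as their standard errors.

\item A long-lag VAR is not a substitute for LP. An LP with few lags is unbiased and efficient. Every VAR with $p\ge h$ has strictly larger variance, and so does every VAR whose lag length falls only moderately short of $h$.

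\item A real trade-off appears only at longer horizons. There the VAR variance levels off at $c/(1-c)$, and the VAR misses an explicit, increasing share of the dynamics at lags it omits.
\end{enumerate}

The main difficulty is that the VAR estimator is a polynomial of growing degree $h$ in $n^2p$ noisy coefficients, so the delta method does not apply. We instead treat the estimator as a martingale indexed by the \emph{lag length}.

\paragraph{Literature.}
Classical limit theory for long autoregressions holds $n$ fixed and requires $p^3/T\to0$ (Berk, 1974; Lewis and Reinsel, 1985). Xu (2023) develops LP inference with a growing lag length, and Ludwig (2024) writes LP exactly in terms of VARs of increasing order. Our model of local mis-specification adapts those of Schorfheide (2005) and Montiel Olea et al.\ (2026). The latter paper has the sharpest existing comparison of the two methods. It holds $n$, $p$, and $h$ fixed, so our results do not contradict it. Nemtyrev and Boldea (2026) and Chen, Pesavento and Vonnak (2026) study combinations of LP and VAR, again with few regressors.

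Cattaneo, Jansson and Newey (2018) treat regressions with proportionally many controls in cross sections. In time series, Mikusheva and S{\o}lvsten (2025) show that many autocorrelated regressors can make least squares inconsistent, and Herbst and Johannsen (2024) derive the small-sample bias of LP. We find no first-order bias when the regressors are many because the lags are many. To our knowledge, no limit distribution for VAR impulse responses was known in this regime.

Our proof borrows three ideas. Bykhovskaya and Gorin (2022) replaced the cyclic lag operator by a Haar orthogonal matrix in order to study cointegration tests with a fixed lag length. Killip and Nenciu (2004) showed that Haar matrices have independent Verblunsky coefficients, which are partial autocorrelations in our language; Gamboa and Rouault (2014) give the block version. Huang, Niles-Weed, Tropp and Ward (2022) supply our method for bounding products of random matrices. What is new is a coupling that remains accurate for lag polynomials of degree proportional to $T/n$, and the solution of the resulting model.

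\paragraph{Outline.}
Section~\ref{sec:tradeoff} sets up the model and states the theorem. Section~\ref{sec:results} draws the three lessons. Section~\ref{sec:conclusion} concludes and lists what remains open. All proofs are in the appendix.

\section{The bias-variance trade-off}\label{sec:tradeoff}

\subsection{Model, estimators, and limit theory}

\paragraph{Model.}
The researcher observes the $n$-vector
\begin{equation}\label{eq:model}
w_t=\bar w+\Theta(L)u_t,\qquad u_t=\varepsilon_t+\mathbf 1(t\ge1)\,\gamma\sum_{k\ge1}\alpha_ku_{1,t-k},\qquad \alpha_k\equiv\frac{\sqrt n}{T}\,\alpha\Big(\frac{nk}{T}\Big).
\end{equation}
The lag polynomial $\Theta(L)=\sum_{j\ge0}\Theta_jL^j$ describes short-run dynamics. The term in $\alpha$ adds delayed effects of the first shock, at lags comparable to the horizon. Since $\sum_k\alpha_k^2$ is of order $1/T$, these effects are of the size at which bias and variance compete.

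Let $e_j$ be the $j$-th unit vector. The outcome is the level $y_t$ of a series whose growth rate is $\Delta y_t=e_\iota'w_t$. The estimand $\theta_h$ is the response of $y_{t+h}$ to a unit impulse in $\varepsilon_{1,t}$, for $t\ge1$. Everything except the function $\alpha(\cdot)$ may depend on $T$.

\begin{asn}\label{asn}
For constants $C,\delta>0$:
\begin{enumerate}
\item[(i)] $\varepsilon_t$ is i.i.d.\ $N(0,I_n)$.
\item[(ii)] $\Theta(z)$ has an inverse $\sum_{j\ge0}\Theta_j^-z^j$, with $\|\Theta_j\|+\|\Theta_j^-\|\le T^Ce^{-j/C}$ and $|\Theta_j'e_\iota|\le Ce^{-j/C}$. The first row of $\Theta_0$ is $e_1'$.
\item[(iii)] $|\gamma|=1$, and $\alpha(\cdot)$ has bounded variation and compact support in $[0,1)$. The long-run response $\lambda\equiv\Theta(1)'e_\iota$ satisfies $|\lambda|\to\sigma>0$ and $\lambda'\gamma\to\mu$.
\item[(iv)] $T^\delta\le n\le T^{1/2-\delta}$, $p/\log T\to\infty$, $np/T\to c\in[0,1)$, and $nh/T\to x\in(0,\infty)$.
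\end{enumerate}
\end{asn}

Part (ii) covers VARMA and state-space models whose poles and zeros stay away from the unit circle. The factor $T^C$ leaves room for pervasive common factors. The condition on $\Theta_0$ says that the shock is the innovation in the first variable, as when an observed shock is ordered first.

\paragraph{Estimators.}
Both estimators use the dates $t=1,\dots,T$, an intercept, and $p$ lags.
\begin{enumerate}
\item \textbf{LP.} $\hat\beta_h$ is the coefficient on $w_{1,t}$ in the least-squares regression of $y_{t+h}-y_{t-1}$ on $w_{1,t}$ and $w_{t-1},\dots,w_{t-p}$.
\item \textbf{VAR.} Let $\hat A(L)=I-\sum_{j=1}^p\hat A_jL^j$ and $\hat\Sigma$ be the least-squares lag polynomial and residual covariance matrix, and write $\hat A(z)^{-1}=\sum_k\hat\Psi_kz^k$. Then $\hat\delta_h\equiv\sum_{k=0}^he_\iota'\hat\Psi_k\hat\Sigma e_1/\hat\Sigma_{11}$.
\end{enumerate}

\paragraph{Trade-off.}
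Define the defective distribution function $K_c$ and its renewal function $V_c$ by
\begin{equation}\label{eq:renewal}
K_c(x)\equiv\frac{\min\{x,c\}}{1-c+\min\{x,c\}},\qquad V_c(x)=K_c(x)+\int_0^xV_c(x-y)\,dK_c(y).
\end{equation}
Equivalently, $V_c=\sum_{m\ge1}K_c^{*m}$, a sum of convolution powers. Define also
\begin{equation}\label{eq:bias}
B_c(x)\equiv(1-c)\int_c^{\max\{c,x\}}\{1+V_c(y-c)\}\,\alpha(y)\,dy.
\end{equation}

\begin{thm}\label{thm:main}
Under Assumption~\ref{asn},
\[
\sqrt n\,(\hat\delta_h-\theta_h)\stackrel d\to N\big(-\mu B_c(x),\ \sigma^2V_c(x)\big).
\]
If $c+x<1$, then jointly
\[
\sqrt n\begin{pmatrix}\hat\beta_h-\theta_h\\ \hat\delta_h-\theta_h\end{pmatrix}\stackrel d\to N\left(\begin{pmatrix}0\\-\mu B_c(x)\end{pmatrix},\ \sigma^2\begin{pmatrix}x/(1-c)&V_c(x)\\V_c(x)&V_c(x)\end{pmatrix}\right).
\]
\end{thm}

The rate $\sqrt n$ is proportional to $\sqrt{T/h}$, the usual rate for a long-horizon cumulative response. Below, ``bias'' and ``variance'' refer to these limit distributions. The short-run dynamics enter only through the scalars $\sigma$ and $\mu$.

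\subsection{Outlook}

The proof has three steps. First, we place the sample on a circle and absorb the end effects with one auxiliary series. Least squares then depends on the data only through a cyclic shift matrix acting on the shocks.

Second, we replace that shift by a Haar-distributed orthogonal matrix, whose eigenvalues are almost equally spaced. In the resulting model the sample partial autocorrelations $\kappa_1,\kappa_2,\dots$ are exactly independent.

Third, we expand both estimators as martingales in $\kappa_1,\kappa_2,\dots$. The VAR uses the first $p$ terms. LP uses the same terms and about $h$ more. To first order, the VAR is thus the conditional expectation of LP given $\kappa_1,\dots,\kappa_p$, which explains the covariance in the theorem. The quadratic variation solves a Riccati recursion, and its solution yields \eqref{eq:renewal}.

\section{Results}\label{sec:results}

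We evaluate estimators by the loss function of Li et al.\ (2024), $\omega\times\text{bias}^2+(1-\omega)\times\text{variance}$, with $\omega\in[0,1)$.

\subsection{LPs and VARs are not equivalent at horizons below the lag length}

\begin{cor}\label{cor:same}
If $x\le c$, then $B_c(x)=0$ and
\[
x<\log\Big(1+\frac{x}{1-c}\Big)<V_c(x)<\frac{x}{1-c}.
\]
If also $c+x<1$, then $\sqrt n(\hat\beta_h-\hat\delta_h)$ has a non-degenerate normal limit with variance $\sigma^2\{x/(1-c)-V_c(x)\}$.
\end{cor}

At a common lag length $p\ge h$, the VAR therefore has lower loss than LP for every $\omega$ and every mis-specification. The additional partial autocorrelations used by LP contribute only noise.

\subsection{An LP with few lags beats every long-lag VAR}

Call an LP \emph{short} if its lag length satisfies Assumption~\ref{asn} with $c=0$.

\begin{cor}\label{cor:short}
Let $x<1$.
\begin{enumerate}
\item[(i)] Short LP has limit distribution $N(0,\sigma^2x)$. No estimator whose limit distribution around $\theta_h$ is the same for all $(\alpha,\gamma)$ has smaller variance.
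\item[(ii)] If $x\le-\log(1-c)$, the VAR has strictly larger variance than short LP.
\item[(iii)] If $x>c$, the VAR is biased for some $(\alpha,\gamma)$.
\end{enumerate}
\end{cor}

Since $c<-\log(1-c)$ for $c>0$, parts (ii) and (iii) together cover every $c\in[0,1)$. So no VAR is both robust and efficient. When $c<x\le-\log(1-c)$, the VAR is less robust \emph{and} less precise than short LP.

The differences can be sizable. At $h=p$ and $c=0.25$, the VAR variance is about $1.17$ times that of short LP, and the variance of LP with the same lags is $1.33$ times that of short LP. At $c=0.4$ the two ratios are $1.33$ and $1.67$. For $n=6$, $T=200$, and $h=20$, the limit formulas give a variance above $0.91\sigma^2$ for a VAR with 20 lags, against $0.68\sigma^2$ for an LP with 4 lags.

\subsection{At longer horizons the VAR buys precision with a known bias}

The total mass of $K_c$ is $c$, so $V_c(x)$ increases to $c/(1-c)$ as $x\to\infty$. The variance of LP instead grows linearly in $x$.

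By \eqref{eq:bias}, the VAR misses the share $(1-c)\{1+V_c(y-c)\}$ of a delayed effect at scaled lag $y>c$. This share equals $1-c$ just beyond the last included lag and rises to 1. A VAR with many regressors thus recovers part of the dynamics at lags that it omits.

For $x<1$, put $\Delta\equiv\sigma^2\{x-V_c(x)\}$. If $\Delta<0$, short LP is preferred for every $\omega$. If $\Delta>0$, as is the case whenever $x\ge c/(1-c)$, short LP is preferred if and only if
\[
\omega\ge\frac{\Delta}{\Delta+\mu^2B_c(x)^2}.
\]

\section{Conclusion and directions for future research}\label{sec:conclusion}

When regressors are numerous, LP and long-lag VARs are different procedures with a strict ranking. Short LP is best, the long-lag VAR is second, and LP with the same long lags is last. A VAR gains precision over short LP only at horizons well beyond its lag length, where it is exposed to the bias \eqref{eq:bias}.

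Several questions remain. First, our proof uses Gaussian shocks. Second, we require the series to be transformed to stationarity before estimation, whereas the baseline of Li et al.\ (2024) runs the regressions in levels. Third, the theorem does not cover fixed $n$, $n$ of order $\sqrt T$ or larger, or LP with $c+x\ge1$. Fourth, we have not assessed the accuracy of the limit at the small values of $n$ common in applications. Finally, it would be useful to have a similar solution for Bayesian VARs.

\appendix
\section{Proofs}

\subsection{Notation}

We set $\alpha=0$ until Section~\ref{app:thm}. Choose an integer $q\le\min\{p/2,\log^2T\}$ with $q/\log T\to\infty$. Fix $\bar x<1$ larger than $c$, than the support of $\alpha$, and than $c+x$ if $c+x<1$. Put
\begin{gather*}
p_0=p-q,\quad p_1=p+q,\quad N=T+p_1-1,\quad \nu=n+1,\quad P=\lfloor\bar xT/n\rfloor,\\
N_j=N-\nu j,\quad s_j=N_j/N,\quad \eta_j=\nu/N_j,\quad \tau=n^{-1/6}+nT^{-1/2}.
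\end{gather*}
For $j\le P$ we have $s_j\asymp1$, $\eta_j\asymp1/P$, and $s_{j+1}=s_j(1-\eta_j)$. Also $P^{-2}=O(1/T)$, and $\tau$ is bounded by a negative power of $T$.

We write $X\prec Y$ or $X=O_\prec(Y)$ if $\Pr(|X|>T^\epsilon Y)\le T^{-D}$ for all $\epsilon,D>0$ and large $T$. A term is \emph{negligible} if it is $O_\prec(T^{-D})$ for all $D$. The operator and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$. A prime denotes the transpose and a star the conjugate transpose. The symbol $\oint$ is the average over $|z|=1$, and $\|a\|_1=\oint\|a(z)\|$, $\|a\|_\infty=\sup_{|z|=1}\|a(z)\|$. We use the standard bound $\oint|\sum_{k\le m}a_kz^k|=O(\log m)$ for scalars $a_k$ with bounded size and total variation. We embed $\mathbb R^n$ in $\mathbb R^\nu$ by appending a zero.

Let $\lambda_j=\sum_{l\le\min\{j,q\}}\Theta_l'e_\iota$ and $\Lambda(z)=\sum_{j=0}^h\lambda_jz^j$. Then
\begin{equation}\label{eq:Lambda}
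\Lambda(z)=\sum_{l\le q}(z^l+\dots+z^h)\,\Theta_l'e_\iota,
\end{equation}
so $\|\Lambda\|_1=O(\log T)$. For a matrix power series $M(z)=\sum_kM_kz^k$, define
\[
\cL(M)=\sum_{k=0}^he_1'M_k\lambda_{h-k}.
\]
This equals $\oint z^{-h}e_1'M(z)\Lambda(z)$ when $M$ is analytic on the closed unit disc. When $\alpha=0$, $\theta_h=\cL(I)$ up to a negligible term.

Given an orthogonal $N\times N$ matrix $U$ and an $N\times\nu$ matrix $Y$, define for matrix polynomials with $\nu$ rows
\[
Za=\sum_kU^kYa_k,\qquad \ip ab=(Za)^*Zb.
\]
Note that $\ip{za}{zb}=\ip ab$. Let $\cP_j$ be the space of vector polynomials of degree at most $j$ that vanish at zero.

\subsection{Auxiliary lemmas: the Haar model}

In the \emph{Haar model}, $Y'Y=I$, and $U$ is independent of $Y$ and uniformly distributed on the orthogonal matrices with determinant $(-1)^N$. Define forward and backward polynomials by $f_0=g_0=I$ and the Levinson--Whittle recursion (Whittle, 1963; Damanik, Pushnitski and Simon, 2008)
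\begin{equation}\label{eq:lev}
f_{j+1}=(f_j-zg_j\kappa)\rho^{-1},\qquad g_{j+1}=(zg_j-f_j\kappa')\tilde\rho^{-1}.
\end{equation}
Here and below $\kappa$ abbreviates $\kappa_{j+1}\equiv\ip{zg_j}{f_j}$, while $\rho=(I-\kappa'\kappa)^{1/2}$ and $\tilde\rho=(I-\kappa\kappa')^{1/2}$. By induction, $\ip{f_j}{f_j}=\ip{g_j}{g_j}=I$, $f_j$ is orthogonal to $\cP_j$, and $g_j$ is orthogonal to all polynomials of degree below $j$. Put
\begin{gather*}
H_j=f_j^{-1},\qquad S_j=zH_jg_j,\qquad D_j=f_j(0),\qquad F_j=D_jH_j,\\
G_j(z)=\sum_{k\ge0}G_{j,k}z^k,\qquad G_{j,k}=(Zf_j)'U^{-k}Y,\qquad X_j=(I-\kappa S_j)^{-1}\kappa H_j.
\end{gather*}
Thus $F_j$ and $D_jG_j$ are the transposed VAR and LP impulse response functions with $j$ lags. For $j\ge l$, let $Q_l^l=S_l$ and $Q_{j+1}^l=zQ_j^l(I-\kappa S_j)^{-1}\tilde\rho$.

\begin{lem}\label{lem:alg}
The matrices $\kappa_1,\dots,\kappa_P$ are independent, and $\kappa_{j+1}$ is distributed as a $\nu\times\nu$ corner of a Haar orthogonal matrix of size $N_j$. On the closed unit disc, $f_j$ is invertible and $\|S_j\|\le1$. Moreover,
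\begin{gather}
(1-z\bar z_0)\sum_{l<j}g_l(z)g_l(z_0)^*=f_j(z)f_j(z_0)^*-g_j(z)g_j(z_0)^*,\label{eq:cd}\\
F_l=I+\sum_{j<l}D_jS_jX_j,\qquad G_l=H_l+\sum_{j=l}^{P-1}Q_j^lX_j+O(z^{P-l+1}).\label{eq:expand}
\end{gather}
\end{lem}

\begin{proof}
Condition on $Y,UY,\dots,U^jY$. This fixes $f_j$, $g_j$, and the action of $U$ on the column space $\mathcal K$ of $(Y,\dots,U^{j-1}Y)$. The rest of $U$ is a uniform isometry, with given orientation, from $\mathcal K^\perp$ to $(U\mathcal K)^\perp$. These spaces have dimension $N_j>\nu$ and contain the orthonormal frames $Zg_j$ and $Zf_j$, respectively. Hence $\kappa=(UZg_j)'Zf_j$ has the stated conditional law.

The identities $\kappa\rho^{-2}=\tilde\rho^{-2}\kappa$ and $\rho^{-2}-\kappa'\tilde\rho^{-2}\kappa=I$, together with their counterparts for $\kappa'$, turn \eqref{eq:lev} into
\[
f_{j+1}(z)f_{j+1}(z_0)^*-g_{j+1}(z)g_{j+1}(z_0)^*=f_j(z)f_j(z_0)^*-z\bar z_0\,g_j(z)g_j(z_0)^*.
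\]
This proves \eqref{eq:cd} by induction. If $f_j$ is invertible on the disc, then \eqref{eq:cd} with $z=z_0$ gives $\|S_j\|\le1$. Then $f_{j+1}=f_j(I-S_j\kappa)\rho^{-1}$ is invertible too. It follows that
\begin{equation}\label{eq:step}
H_{j+1}=\rho(I-S_j\kappa)^{-1}H_j,\quad S_{j+1}=z\rho(I-S_j\kappa)^{-1}(S_j-\kappa')\tilde\rho^{-1},\quad D_{j+1}=D_j\rho^{-1},
\end{equation}
which yields the expansion of $F_l$.

Let $J_j(z)=\sum_{k\ge0}z^k(UZg_j)'U^{-k}Y$. From \eqref{eq:lev} and $(Zg_{j+1})'Y=0$,
\[
G_{j+1}=\rho^{-1}(G_j-\kappa'J_j),\qquad zJ_{j+1}=\tilde\rho^{-1}(J_j-\kappa G_j).
\]
The same matrix identities show that $f_jG_j-zg_jJ_j$ does not depend on $j$. It equals $I$ at $j=0$. So $G_j=H_j+S_jJ_j$, and therefore $J_j=X_j+z(I-\kappa S_j)^{-1}\tilde\rho J_{j+1}$. Iterating gives the expansion of $G_l$, with remainder $Q_P^lJ_P$.
\end{proof}

A Haar corner can be written as the top block of $W(W'W)^{-1/2}$ with $W$ Gaussian. So $\|\kappa_j\|\le CP^{-1/2}$ for all $j\le P$, outside an event of probability $O(Pe^{-n})$. In the next two proofs we condition on these bounds. This preserves independence and the invariance of each $\kappa_j$ under left and right orthogonal multiplication. Odd moments therefore vanish. For deterministic $M$, up to negligible factors,
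\begin{equation}\label{eq:mom}
E[\kappa M\kappa']=E[\kappa'M\kappa]=\tr(M)I/N_j,\qquad E[\kappa M\kappa]=M'/N_j.
\end{equation}
Each entry of $\kappa$ is $O(T^{-1/2})$ in every $L^m$ norm. All $\prec$ bounds at fixed $z$ in these two proofs hold in every $L^m$ norm as well, so they can be integrated over $z$.

\begin{lem}\label{lem:size}
Uniformly in $l\le j\le P$, the norms $\|f_j\|_\infty$, $\|g_j\|_\infty$, $\|H_j\|_\infty$ are $O_\prec(1)$, and so is $\|Q_j^l(z)\|$ for each $|z|=1$. Also $\|s_j^{1/2}D_j-I\|\prec P^{-1/2}$. For deterministic unit vectors $v_1,v_2$, we have $\|v_1'(F_j-I)v_2\|_\infty\prec n^{-1/2}$.
\end{lem}

\begin{proof}
For $m\ge2$, let $\|M\|_{(m)}$ be the $L^m$ norm of the Schatten $m$-norm of $M$. If $E[M_2\mid M_1]=0$, then
\[
\|M_1+M_2\|_{(m)}^2\le\|M_1\|_{(m)}^2+(m-1)\|M_2\|_{(m)}^2
\]
(Ricard and Xu, 2016; Huang et al., 2022).

Fix $|z|=1$. At each step, $f_j$, $H_j$, and $z^{-j}Q_j^l$ are multiplied on one side by a matrix $I+\Xi$, where $\|\Xi\|\le CP^{-1/2}$ and the conditional mean of $\Xi$ has norm at most $C/P$. So their squared $(m)$-norms grow by a factor of at most $1+Cm/P$ per step, and stay below $e^{Cm}\nu^{2/m}$. Since $m$ is arbitrary, the bounds at fixed $z$ follow. A grid of $T^2$ points and Bernstein's inequality for polynomials make them uniform in $z$, first for $f_j$ and then for its inverse. By \eqref{eq:cd}, $\|g_j\|=\|f_j\|$ on the circle.

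The matrix $s_j^{1/2}D_j$ is multiplied at each step by $(1-\eta_j)^{1/2}\rho^{-1}=I+\Xi$, with $\|\Xi\|\le C/P$ and $\|E\Xi\|\le C/P^2$. The same inequality, applied to the sum of its increments, gives the bound $P^{-1/2}$.

Finally, the difference $X_j-\kappa H_j$ has norm $O_\prec(1/P)$. Its conditional mean has norm $O_\prec(1/T)$, by \eqref{eq:mom}. By Burkholder's inequality, replacing $X_j$ with $\kappa H_j$ in \eqref{eq:expand} changes any fixed bilinear form by
\begin{equation}\label{eq:lin}
O_\prec(P^{-1/2}+P/T)=O_\prec(\tau n^{-1/2}).
\end{equation}
After this replacement, $v_1'(F_j-I)v_2$ is a martingale with at most $P$ increments of size $O_\prec(T^{-1/2})$. It is therefore $O_\prec(n^{-1/2})$, and the grid gives uniformity in $z$.
\end{proof}

\begin{lem}\label{lem:clt}
Let $\mathcal S=T\sum_k\alpha_ke_1'G_{0,k}\gamma$, with $\alpha_k$ as in \eqref{eq:model}. Then
\[
\big(\sqrt n\,\cL(D_{p_0}G_{p_0}-I),\ \sqrt n\,\cL(F_{p_0}-I),\ \mathcal S\big)
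\]
converges to a centered normal vector. Its first two coordinates have the covariance matrix in Theorem~\ref{thm:main}. Their covariances with the third are $\mu\int_0^x\alpha$ and $\mu\int_0^x\alpha-\mu B_c(x)$, and the third has variance $\int\alpha^2$. The first coordinate is omitted if $c+x\ge1$.
\end{lem}

\begin{proof}
Write $l=p_0$.

\emph{Step 1: martingale representation.} By \eqref{eq:expand} and \eqref{eq:lin}, each coordinate equals
\[
\sqrt n\sum_{j<P}\oint e_1'A_j(z)\kappa_{j+1}H_j(z)v(z)+O_\prec(\tau).
\]
The integrands for LP, VAR, and $\mathcal S$ are
\[
A_j^L=A_j^V+D_lQ_j^l\mathbf 1(j\ge l),\qquad A_j^V=D_jS_j\mathbf 1(j<l),\qquad A_j^S=Q_j^0.
\]
The weight $v(z)=\sum_kv_kz^{-k}$ has $v_k=\lambda_{h-k}\mathbf 1(0\le k\le h)$ in the first two cases, and $v_k=\alpha(nk/T)\gamma\mathbf 1(k\ge1)$ in the third. In all cases $\|v\|_1=O(\log T)$. The fourth moments of the increments sum to $O_\prec(1/P)$. By the martingale central limit theorem (Hall and Heyde, 1980, Corollary 3.1), it remains to find the limits of the conditional covariances.

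For $|z_1|=|z_2|=1$, put $\xi=z_1z_2$ and $[A,\tilde A]=\tr\{A(z_1)\tilde A(z_2)'\}/\nu$. By \eqref{eq:mom}, the conditional covariance of two coordinates is
\[
\frac n\nu\sum_j\eta_j\oint\!\oint\{e_1'A_j(z_1)\tilde A_j(z_2)'e_1\}\{v(z_1)'H_j(z_1)'H_j(z_2)\tilde v(z_2)\}.
\]
The laws of the two matrix products here are invariant under orthogonal conjugation. By concentration on the sphere, each can be replaced by its normalized trace times $I$, at a total cost of $O_\prec(n^{-1/2})$. Suppose we show that
\begin{equation}\label{eq:kernel}
\sum_j\eta_j[A_j,\tilde A_j][H_j,H_j]=\Omega(\xi)+O_\prec(n^{-1/2})
\end{equation}
for a deterministic $\Omega(\xi)=\sum_k\Omega_k\xi^k$. Then the conditional covariance is $(n/\nu)\sum_k\Omega_kv_k'\tilde v_k+o_p(1)$.

\emph{Step 2: recursions for the traces.} Expanding to second order in $\kappa$, with $S=S_j$,
\begin{align*}
S_{j+1}/z&=S+(S\kappa S-\kappa')+(S\kappa S\kappa S-\tfrac12\kappa'\kappa S-\tfrac12S\kappa\kappa')+\cdots,\\
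H_{j+1}&=(I+S\kappa+S\kappa S\kappa-\tfrac12\kappa'\kappa+\cdots)H_j,\\
Q_{j+1}/z&=Q_j(I+\kappa S+\kappa S\kappa S-\tfrac12\kappa\kappa'+\cdots).
\end{align*}
Here $Q$, and $\tilde Q$ below, denote $Q^0$ or $Q^l$. Let $r_j=[S_j,S_j]$, so that $|r_j|\le1$ and $r_0=\xi$. Taking conditional expectations with \eqref{eq:mom} gives
\begin{equation}\label{eq:traces}
\begin{aligned}
r_{j+1}&\simeq\xi\{r_j+\eta_j(1-r_j)^2\},\\
[H_{j+1},H_{j+1}]&\simeq[H_j,H_j]\{1+\eta_j(r_j-1)\},\\
[Q_{j+1},\tilde Q_{j+1}]&\simeq\xi[Q_j,\tilde Q_j]\{1+\eta_j(r_j-1)\},\\
[S_{j+1},Q_{j+1}]&\simeq\xi[S_j,Q_j]\{1+\eta_j(r_j-\tfrac32)\}.
\end{aligned}
\end{equation}
The symbol $\simeq$ omits a martingale difference of size $O_\prec(T^{-1/2})$ and a predictable term of size $O_\prec(1/T)$. The predictable term collects the expectations of the form $E[\kappa M\kappa]$ and the terms of order four and higher.

We have $|\xi|=1$ and $\sum_j\eta_j=O(1)$. By Burkholder's and Gronwall's inequalities, each trace is within $O_\prec(\sqrt{P/T})=O_\prec(n^{-1/2})$ of any bounded deterministic sequence that has the same initial value and solves \eqref{eq:traces} up to $O(P^{-2})$ per step.

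\emph{Step 3: solution.} Let $\chi_0=1$, $\zeta_0=\xi$, and
\[
\chi_{j+1}=\chi_j-\eta_j\zeta_j,\qquad \zeta_{j+1}=\xi\{(1-2\eta_j)\zeta_j+\eta_j\chi_j\}.
\]
Both sequences are bounded on the circle. Since $\eta_{j+1}(1-\eta_j)=\eta_j$, we have $\eta_{j+1}(\xi\chi_{j+1}-\zeta_{j+1})=\eta_j\xi(\chi_j-\zeta_j)$. Induction then gives
\begin{equation}\label{eq:conserved}
\eta_j(\xi\chi_j-\zeta_j)=(1-\xi)(1-\chi_j),\qquad\text{hence}\qquad \chi_{j+1}=\xi(1-\eta_j)\chi_j+1-\xi.
\end{equation}
The last recursion has the solution
\begin{equation}\label{eq:chi}
\chi_j=1-\sum_{k=1}^j\Big(\frac{N_j}{N_{j-k+1}}-\frac{N_j}{N_{j-k}}\Big)\xi^k.
\end{equation}
The terms in parentheses are positive and sum to $1-s_j$. So $|\chi_j|\ge s_j$ on the closed disc. Put $\psi_j=1/\chi_j$ and $\phi_j=s_j\xi^j\psi_j$. Then $\zeta_j\psi_j$ solves the first line of \eqref{eq:traces} up to $O(P^{-2})$, and $\psi_{j+1}=\psi_j/(1-\eta_j\zeta_j\psi_j)$. Hence, up to $O_\prec(n^{-1/2})$,
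\begin{gather*}
r_j=\zeta_j\psi_j,\qquad [H_j,H_j]=s_j\psi_j,\qquad [S_j,Q_j^0]=\xi s_j^{1/2}\phi_j,\qquad [Q_j^0,Q_j^0]=\xi\phi_j,\\
[Q_j^l,Q_j^0]=\xi s_l^{1/2}\phi_j,\qquad [Q_j^l,Q_j^l]=\zeta_l\psi_l\phi_j/\phi_l\qquad(j\ge l).
\end{gather*}

We now sum over $j$ in \eqref{eq:kernel}. By Lemma~\ref{lem:size}, $D_j$ may be replaced with $s_j^{-1/2}I$. We use $\eta_js_j=\eta_0$, $\psi_{j+1}=\psi_j+O(1/P)$, and the two telescoping identities
\[
\psi_{j+1}-\psi_j=\eta_j\zeta_j\psi_j\psi_{j+1},\qquad \phi_j-\phi_{j+1}=(1-\xi)\phi_j\psi_{j+1}.
\]
The second follows from \eqref{eq:conserved}. This proves \eqref{eq:kernel}, with
\begin{gather*}
\Omega^{VV}=\Omega^{LV}=\psi_l-1,\qquad \Omega^{LL}=\psi_l-1+\eta_l\zeta_l\psi_l\frac{1-\phi_P/\phi_l}{1-\xi},\\
\Omega^{VS}=\eta_0\xi\frac{1-\phi_l}{1-\xi},\qquad \Omega^{LS}=\Omega^{SS}=\eta_0\xi\frac{1-\phi_P}{1-\xi}.
\end{gather*}

\emph{Step 4: limits.} We have $\zeta_l(0)=0$, so \eqref{eq:conserved} gives $\Omega^{LL}=\eta_l\xi/(1-\xi)+O(\xi^{P-l+1})$. Thus $\Omega^{LL}_k=\eta_l$ for $1\le k\le h$, and $h\eta_l\to x/(1-c)$. Similarly, $\Omega^{LS}_k=\Omega^{SS}_k=\eta_0$ for $1\le k\le P$.

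In \eqref{eq:chi} with $j=l$, the first $k$ terms in parentheses sum to $1-N_l/N_{l-k}$ for $k\le l$. These partial sums converge to $K_c(y)$ when $nk/T\to y$. Write $\psi_l=\sum_k\psi_{l,k}\xi^k=\sum_{m\ge0}(1-\chi_l)^m$. The $m$-th term has total mass $(1-s_l)^m$, so dominated convergence gives
\[
\sum_{1\le k\le yT/n}\psi_{l,k}\to V_c(y).
\]
The convergence is locally uniform, because the sums are monotone and $V_c$ is continuous. Finally,
\[
\Omega^{VS}_k=\eta_0\Big(1-s_l\sum_{0\le m<k-l}\psi_{l,m}\Big),\qquad k\ge1.
\]
Since $\lambda_j$ approaches $\lambda$ geometrically, up to a negligible term, the sums $\sum_k\Omega_kv_k'\tilde v_k$ have the stated limits.
\end{proof}

\subsection{Auxiliary lemmas: from the data to the Haar model}

Place the $N+1$ dates $1-p_1,\dots,T$ on a circle. Identify $\mathbb R^N$ with the series on this circle that sum to zero. Let $\tilde U$ be the cyclic lag operator. Let $\mathcal E$ be the matrix of de-meaned shocks, which is a standard Gaussian $N\times n$ matrix. Let $d$ be the de-meaned indicator of date $T$, and put $\tilde Y=(\mathcal E/\sqrt N,d)$. Write $\tilde Z$ and $\ipd\cdot\cdot$ for the objects built from $(\tilde U,\tilde Y)$.

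The lags $\tilde Ud,\dots,\tilde U^{p_1}d$ are dummies for the pre-sample dates. Including them turns a regression on the circle into a regression on $t=1,\dots,T$ with an intercept.

\begin{lem}\label{lem:couple}
One can construct $(U,Y)$ such that $\ip\cdot\cdot$ has the law of the Haar model and, simultaneously for all matrix polynomials $a,b$ of degree at most $P$,
\[
\|\ip ab\|+\|\ipd ab\|\prec\|a\|_1\|b\|_\infty,\qquad \|\ipd ab-\ip ab\|_F\prec\tau\|a\|_1\|b\|_\infty.
\]
The construction uses only $\mathcal E$ and variables independent of $\mathcal E$. Replacing $\mathcal E$ by $\mathcal EO$, with $O$ orthogonal, leaves $U$ unchanged and multiplies $Y$ and $\tilde Y$ on the right by $\operatorname{diag}(O,1)$.
\end{lem}

\begin{proof}
The eigenvalues of $\tilde U$ are the $(N+1)$-th roots of unity other than 1. The vector $d$ has a component of modulus $(N+1)^{-1/2}$ along each eigenvector. A Haar orthogonal matrix with determinant $(-1)^N$ has the same real eigenvalues as $\tilde U$. Its $k$-th eigenangle in $(0,\pi)$ is $2\pi k/N+O_\prec(1/N)$ (Meckes and Meckes, 2013, Sections 4--5). Let $U^\circ$ have the eigenvectors of $\tilde U$ and the eigenvalues of such a matrix, in the same order. Let $d^\circ\sim N(0,I/N)$, with $U^\circ$, $d^\circ$, and $\mathcal E$ independent.

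Split the eigenvectors into \emph{bands} of about $\ell=n^{1/3}$ consecutive frequencies, symmetrically under conjugation. Choose a real orthogonal matrix $W$, depending only on $d^\circ$, that preserves each band and maps the component of $d^\circ$ in each band to a positive multiple of the component of $d$. To do so, use a unitary map and its conjugate on each pair of conjugate bands, and a real rotation on the band around $-1$. Put
\[
U=WU^\circ W',\qquad Y^\circ=(\mathcal E/\sqrt N,Wd^\circ),\qquad Y=Y^\circ(Y^{\circ\prime}Y^\circ)^{-1/2}.
\]
The matrix $W'Y^\circ$ has i.i.d.\ Gaussian entries and is independent of $U^\circ$. The form $\ip\cdot\cdot$ does not depend on the choice of orthonormal basis of $\mathbb R^N$. Hence it has the law of the Haar model. The last claim of the lemma is immediate.

Merge consecutive bands into \emph{blocks} $\mathcal I$ of dimension $\asymp n$, with central frequencies $\vartheta_{\mathcal I}$. There are $\asymp P$ blocks. A subscript $\mathcal I$ denotes projection on a block. On block $\mathcal I$, write $U=\exp\{\mathrm i(\vartheta_{\mathcal I}+\Delta)\}$ and $\tilde U=\exp\{\mathrm i(\vartheta_{\mathcal I}+\tilde\Delta)\}$, with $\Delta,\tilde\Delta$ Hermitian. On each band, $\Delta$ and $\tilde\Delta$ are within $O_\prec(\ell/T)$ of the same scalar. So, outside an event of negligible probability,
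\[
\|\Delta\|+\|\tilde\Delta\|\le C/P,\qquad \|\Delta-\tilde\Delta\|\prec\ell/T.
\]
In each band, the norms of $d^\circ$ and $d$ agree up to a factor $1+O_\prec(\ell^{-1/2})$. Also $\|(Y^{\circ\prime}Y^\circ)^{-1/2}-I\|_F\prec nT^{-1/2}$. Together with the usual bound on the norm of a Gaussian matrix, this gives
\[
\|Y_{\mathcal I}\|+\|\tilde Y_{\mathcal I}\|\prec P^{-1/2},\qquad \|Y_{\mathcal I}-\tilde Y_{\mathcal I}\|_F\prec\tau P^{-1/2}.
\]

Let $a^{(m)}$ be the $m$-th derivative of $\vartheta\mapsto a(e^{\mathrm i\vartheta})$. Then
\[
(Za)_{\mathcal I}=\sum_{m\ge0}\Delta^mY_{\mathcal I}\,a^{(m)}(\vartheta_{\mathcal I})/m!,
\]
and likewise for $\tilde Z$. Put $a_{\mathcal I}^\sharp=\sum_m(2C/P)^m\|a^{(m)}(\vartheta_{\mathcal I})\|/m!$. We use $\|\Delta^m-\tilde\Delta^m\|\le m(C/P)^{m-1}\|\Delta-\tilde\Delta\|$, $\|Y_{\mathcal I}\|_F\le\sqrt\nu\|Y_{\mathcal I}\|$, and $P\sqrt n\,\ell/T=O(\tau)$. They give
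\[
\|(Za)_{\mathcal I}\|+\|(\tilde Za)_{\mathcal I}\|\prec P^{-1/2}a_{\mathcal I}^\sharp,\qquad \|(Za-\tilde Za)_{\mathcal I}\|_F\prec\tau P^{-1/2}a_{\mathcal I}^\sharp.
\]
Bernstein's inequality bounds the $L^1$ and $L^\infty$ norms of $a^{(m)}$ by $P^m$ times those of $a$. Moreover, $\sum_{\mathcal I}\|a^{(m)}(\vartheta_{\mathcal I})\|\le C(P\|a^{(m)}\|_1+\|a^{(m+1)}\|_1)$. Hence $\sum_{\mathcal I}a_{\mathcal I}^\sharp\le CP\|a\|_1$ and $\max_{\mathcal I}b_{\mathcal I}^\sharp\le C\|b\|_\infty$. Summing over blocks completes the proof.
\end{proof}

Call a random matrix $M$ \emph{equivariant} if replacing $\mathcal E$ by $\mathcal EO$ multiplies it by $\operatorname{diag}(O,1)$, or by $O$, on the right, and by some orthogonal matrix on the left. Taking $O$ uniformly distributed shows that, for a deterministic unit vector $v\in\mathbb R^n$,
\begin{equation}\label{eq:inv}
|Mv|\prec n^{-1/2}\|M\|_F.
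\end{equation}
The matrices to which we apply this bound depend on points of the circle with polynomially bounded derivatives. A grid then makes the bound uniform in those points.

Let $\cV$ be a deterministic real subspace with $\cP_{p_0}\subset\cV\subset\cP_{p_1}$. Let $\Pi$ and $\tilde\Pi$ be the orthogonal projections on $\cV$ for $\ip\cdot\cdot$ and $\ipd\cdot\cdot$, acting column by column. Put $\Phi_j=F_j^{-1}=f_jD_j^{-1}$, $\Phi=\Phi_{p_0}$, and $\hat\Phi=I-\tilde\Pi I$. So $\hat\Phi$ is the residual filter from a regression on $\tilde Z\cV$.

\begin{lem}\label{lem:proj}
For all vector polynomials $b$ of degree at most $P$, $\|b\|_\infty\prec P|\tilde Zb|$. There is an equivariant polynomial $\Gamma$ with $\sup_{|z|=1}\|\Gamma(z)\|_F\prec\tau$ such that, simultaneously for all vectors $v$,
\[
\|(\hat\Phi-\Phi)v\|_\infty\prec\|\Gamma v\|_\infty.
\]
\end{lem}

\begin{proof}
For $|z_0|=1$, let $k_{z_0}$ be the reproducing kernel of $\cV$, so that $(\Pi b)(z_0)=\ip{k_{z_0}}b$. The columns of $zg_j$, $j<p_0$, form an orthonormal basis of $\cP_{p_0}$. By \eqref{eq:cd} and Lemma~\ref{lem:size}, their contribution to $k_{z_0}(z)$ has norm $O_\prec(\min\{P,|z-z_0|^{-1}\})$. The rest of $\cV$ lies in the span of the $2q$ blocks $zg_j$, $p_0\le j<p_1$, and contributes $O_\prec(q)$. Thus $\|k_{z_0}\|_1\prec1$ and $\|k_{z_0}\|_\infty\prec P$. In particular, $\|\Pi b\|_\infty\prec\|b\|_\infty$.

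The same bounds hold for the kernel of all polynomials of degree at most $P$. For that kernel, Lemma~\ref{lem:couple} gives $\|b\|_\infty\prec P|\tilde Zb|+\tau\|b\|_\infty$. This proves the first claim, so $\tilde\Pi$ is well defined.

For a matrix polynomial $b$, put $\tilde b=b-\tilde\Pi b$. Then
\[
(\tilde\Pi b-\Pi b)(z_0)=-\ip{k_{z_0}}{\tilde b}=\ipd{k_{z_0}}{\tilde b}-\ip{k_{z_0}}{\tilde b},
\]
which has Frobenius norm $O_\prec(\tau\|\tilde b\|_\infty)$. Since $\tau$ is polynomially small, we conclude that
\begin{equation}\label{eq:projdiff}
\|\tilde\Pi b\|_\infty\prec\|b\|_\infty,\qquad \sup_{|z|=1}\|(\tilde\Pi b-\Pi b)(z)\|_F\prec\tau\|b\|_\infty.
\end{equation}

Let $\Gamma$ be the $\ipd\cdot\cdot$-projection of $\Phi$ on $\cP_{p_1}$. It is equivariant. The $\ip\cdot\cdot$-projection of $\Phi$ on $\cP_{p_1}$ is
\[
\Phi_{p_0}-\Phi_{p_1}=\sum_{p_0\le j<p_1}zg_j\kappa_{j+1}D_j^{-1},
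\]
whose Frobenius norm is $O_\prec(nT^{-1/2})$. So \eqref{eq:projdiff}, applied to $\cP_{p_1}$, gives the bound on $\Gamma$. Finally, $\Phi-I$ has columns in $\cV$, so $\hat\Phi=\Phi-\tilde\Pi\Phi=\Phi-\tilde\Pi\Gamma$. The last claim follows from \eqref{eq:projdiff}.
\end{proof}

\begin{lem}\label{lem:reduce}
$\hat\delta_h=\cL(F_{p_0})+O_\prec(\tau n^{-1/2})$. If $c+x<1$, then $\hat\beta_h=\cL(D_{p_0}G_{p_0})+O_\prec(\tau n^{-1/2})$.
\end{lem}

\begin{proof}
We drop the subscript $p_0$ from $F,D,G,s$. The subscripts $w$ and $d$ denote the first $n$ coordinates and the last coordinate.

\emph{Step 1: short-run dynamics.} Truncating $\Theta$ at lag $q$ changes the data negligibly, so let $\Theta$ be truncated. The controls and the pre-sample dummies then span $\tilde Z\cV^\circ$. Here $\cV^\circ\subset\cP_{p_1}$ consists of the polynomials with $w$-part $\Theta(z)'a(z)$, where $a(0)=0$ and $\deg a\le p$, and with any admissible $d$-part.

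Take $b\in\cP_{p_0}$ of unit norm. Choosing $a(z)=\sum_{j\le q}\Theta_j^{-\prime}z^jb_w(z)$ shows that $b$ is at negligible distance from $\cV^\circ$. So $\cV^\circ$ is at negligible distance from a space $\cV$ of the same dimension with $\cP_{p_0}\subset\cV\subset\cP_{p_1}$. By Lemma~\ref{lem:proj} and Assumption~\ref{asn}(ii), all the regressions involved have polynomially bounded condition numbers. These replacements therefore have negligible effects.

The columns of $\Theta(z)'-\Theta_0'$ lie in $\cP_q\subset\cV$. So, up to negligible terms,
\[
\hat\Phi_{ww}(z)'=\Theta_0^{-1}\hat A(z)\Theta(z),\qquad \hat\Sigma\propto\Theta_0\Sigma^\varepsilon\Theta_0',\qquad \Sigma^\varepsilon\equiv(\ipd{\hat\Phi}{\hat\Phi})_{ww}.
\]
Lemma~\ref{lem:proj} and \eqref{eq:inv} give
\begin{equation}\label{eq:col}
\|(\hat\Phi-\Phi)e_1\|_\infty\prec\tau n^{-1/2}.
\end{equation}
We have $\ipd{\hat\Phi}{\hat\Phi e_1}=\ipd\Phi{\hat\Phi e_1}$. Apply \eqref{eq:col}, and then Lemma~\ref{lem:couple} with \eqref{eq:inv}. This shows that the vector equals $\ip\Phi\Phi e_1=(DD')^{-1}e_1$ up to $O_\prec(\tau n^{-1/2})$. By Lemma~\ref{lem:size},
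\begin{equation}\label{eq:sigma}
|\Sigma^\varepsilon e_1-se_1|\prec\tau n^{-1/2}.
\end{equation}

\emph{Step 2: VAR.} Block inversion gives $\Phi_{ww}^{-1}=F_{ww}-F_{wd}F_{dd}^{-1}F_{dw}$. By Lemma~\ref{lem:size} and the maximum principle, $F_{dd}=1+O_\prec(n^{-1/2})$ on the closed disc. So $\Phi_{ww}^{-1}$ is analytic there with norm $O_\prec(1)$. For a deterministic unit vector $v\in\mathbb R^n$, the same lemma gives $\|e_1'\Phi_{ww}^{-1}v-e_1'Fv\|_\infty\prec1/n$.

Since $\|\hat\Phi-\Phi\|_\infty\prec\tau$, the inverse $\hat\Phi_{ww}^{-1}$ is also analytic on the disc with norm $O_\prec(1)$. For $|z|=1$, Lemma~\ref{lem:proj} and \eqref{eq:inv} yield
\[
|\{\hat\Phi_{ww}(z)^{-1}-\Phi_{ww}(z)^{-1}\}v|\prec\sup_{|z_0|=1}|\Gamma(z_0)\Phi_{ww}(z)^{-1}v|\prec\tau n^{-1/2}.
\]
Because $\Theta_0'e_1=e_1$, Step 1 gives, up to a negligible term,
\[
\hat\delta_h=\oint z^{-h}(\Sigma^\varepsilon e_1/\Sigma^\varepsilon_{11})'\hat\Phi_{ww}(z)^{-1}\Lambda(z).
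\]
The first claim now follows from \eqref{eq:Lambda} and \eqref{eq:sigma}.

\emph{Step 3: LP.} The series $R=\tilde Z\hat\Phi e_1$ vanishes on the pre-sample dates. On the other dates it is $N^{-1/2}$ times the residual of $w_{1,t}$ on the controls. The outcome $y_{t+h}-y_{t-1}$ equals $\sum_{k=0}^h\lambda_{h-k}'\varepsilon_{t+k}$, plus a constant and lags of the shocks that lie in $\tilde Z\cV$. So, up to a negligible term,
\[
\Sigma^\varepsilon_{11}\hat\beta_h=N^{-1/2}\sum_{t=1}^TR_t\sum_{k=0}^h\lambda_{h-k}'\varepsilon_{t+k}.
\]

Suppose first that dates beyond $T$ are wrapped around the circle. The right side then becomes $\ipd{z^h\hat\Phi e_1}\Lambda$. By \eqref{eq:col} we may replace $\hat\Phi$ with $\Phi$. By Lemma~\ref{lem:couple} and \eqref{eq:inv}, applied to each term of \eqref{eq:Lambda}, we may replace $\ipd\cdot\cdot$ with $\ip\cdot\cdot$. Each replacement costs $O_\prec(\tau n^{-1/2})$. What remains is $\cL(D'^{-1}G)$. By Lemma~\ref{lem:size}, it equals $s\cL(DG)+O_\prec(P^{-1/2})$.

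It remains to bound the error from wrapping. By \eqref{eq:Lambda}, it is enough to bound
\begin{equation}\label{eq:wrap}
\sum_{j=0}^{h-1}\sum_{k=1}^hR_{T-j}\,o_k\,\mathbf 1(j+k\le h'),\qquad o_k=N^{-1/2}v'(\varepsilon_{T+k}-\varepsilon_{k-p_1}),
\end{equation}
for deterministic unit vectors $v$ and $h'\le h$. The $o_k$ are independent Gaussians, so $\|\sum_ko_kz^k\|_\infty\prec n^{-1/2}$. Next, $R_{T-j}=\ipd{z^{h-j}e_\nu}{z^h\hat\Phi e_1}$. Hence, for $|z_0|=1$,
\[
\sum_{j<h}R_{T-j}z_0^j=\ipd a{z^h\hat\Phi e_1}
\]
for a polynomial $a$ proportional to $e_\nu$ with $\|a\|_1=O(\log T)$. The row vector $\ipd a{z^h\Phi}$ is equivariant with norm $O_\prec(1)$. By \eqref{eq:inv} and \eqref{eq:col}, the sum is $O_\prec(n^{-1/2})$ uniformly in $z_0$. Expression \eqref{eq:wrap} is the average over the circle of the product of these two trigonometric sums and $\sum_{m\le h'}z^{-m}$. It is therefore $O_\prec(1/n)$. Dividing by $\Sigma^\varepsilon_{11}$ and using \eqref{eq:sigma} completes the proof.
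\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{app:thm}

The estimators are functions of $(u_t)_{t\le T+h}$. The log likelihood ratio of model \eqref{eq:model} against $\alpha=0$ is
\[
\sum_{t=1}^{T+h}m_t\gamma'u_t-\frac12\sum_{t=1}^{T+h}m_t^2,\qquad m_t=\sum_k\alpha_ku_{1,t-k}.
\]
Consider it under $\alpha=0$. The sum $\sum_tm_t^2$ has mean tending to $\int\alpha^2$ and variance $O(P/T)$.

The first sum differs from its analogue on the circle by terms at $O(P)$ dates, whose total variance is $O(P/T)$. De-meaning changes it by $O_p(\sum_k|\alpha_k|)=O_p(n^{-1/2})$. So it equals $N\sum_k\alpha_k\ipd{z^ke_1}\gamma+o_p(1)$. The polynomial $\sum_kT\alpha_kz^k$ has $L^1$ norm $O(\sqrt n\log T)$. By Lemma~\ref{lem:couple} and \eqref{eq:inv}, the log likelihood ratio is therefore
\begin{equation}\label{eq:lan}
\mathcal S-\tfrac12\textstyle\int\alpha^2+o_p(1).
\end{equation}

Lemmas~\ref{lem:clt} and~\ref{lem:reduce} give the joint limit, under $\alpha=0$, of this ratio and of $\sqrt n\{\hat\beta_h-\cL(I)\}$ and $\sqrt n\{\hat\delta_h-\cL(I)\}$. Now apply Le Cam's third lemma (van der Vaart, 1998, Example 6.7). Under \eqref{eq:model}, the last two variables are asymptotically normal with the same covariance matrix, and with means $\mu\int_0^x\alpha$ and $\mu\int_0^x\alpha-\mu B_c(x)$.

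Finally, put $\bar\alpha(z)=\sum_k\alpha_kz^k$. The impulse responses of $w_t$ to $\varepsilon_{1,t}$ have generating function
\[
\Theta(z)\Big\{e_1+\gamma\,\frac{\bar\alpha(z)}{1-\gamma_1\bar\alpha(z)}\Big\}.
\]
Since $\sum_k|\alpha_k|=O(n^{-1/2})$, we obtain $\sqrt n\{\theta_h-\cL(I)\}\to\mu\int_0^x\alpha$. Subtracting this limit from the two means proves the theorem. \qed

\subsection{Proofs of Corollaries~\ref{cor:same} and~\ref{cor:short}}

For $x\le c$, rescaling \eqref{eq:renewal} gives $V_c(x)=\int_0^{x/(1-c)}v$. Here $v=k+k*v$, $k(y)=(1+y)^{-2}$, and $*$ denotes convolution on $[0,\infty)$. Put $g(y)=(1+y)^{-1}$, so that $k*1=1-g$. Then
\[
1-v=(g-k)+k*(1-v),\qquad v-g=(k+k*g-g)+k*(v-g).
\]
For $y>0$ we have $g>k$. Because $g$ is decreasing, we also have $k*g>g(1-g)=g-k$. Both forcing terms are thus positive, and iteration gives $g<v<1$. Integrating yields the two bounds on $V_c(x)$. Also $\log\{1+x/(1-c)\}=\int_0^x(1-c+y)^{-1}dy>x$ for $x\le c$. The rest of Corollary~\ref{cor:same} follows from Theorem~\ref{thm:main}.

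For Corollary~\ref{cor:short}(i), the limit distribution is Theorem~\ref{thm:main} with $c=0$. Consider the submodel $\alpha=t\,\mathbf 1_{[0,x]}$, $\gamma=\lambda/|\lambda|$, indexed by $t\in\mathbb R$. By \eqref{eq:lan}, it is locally asymptotically normal with information $x$. In it, $\sqrt n\{\theta_h-\cL(I)\}\to t\sigma x$. The convolution theorem (van der Vaart, 1998, Chapter 8) then bounds the variance from below by $(\sigma x)^2/x=\sigma^2x$.

Part (ii) is Corollary~\ref{cor:same} when $x\le c$. When $c<x\le-\log(1-c)$, that corollary gives $V_c(x)\ge V_c(c)>-\log(1-c)\ge x$. Part (iii) follows from \eqref{eq:bias} in the same submodel. \qed

\end{document}
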